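\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Exa}[Thm]{Example}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\K{\mathbb K}
\def\id{{\sf id}}
\def\g{\mathfrak g}
\def\n{\mathfrak n}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\p{\partial}
\def\hG{\widehat G}

\begin{document}

\title{Normal Subgroups of Groups of Analytic Germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A group of germs has some obvious normal subgroups, defined by conditions on a finite jet. We prove that there are no other nontrivial ones in the group of all real or complex analytic diffeomorphism germs in $n$ variables, or in its volume-preserving and symplectic subgroups, and we give the complete list. This follows from a factorization theorem: given any germ $F\ne\id$, every germ tangent to the identity to sufficiently high order is a product of at most $20n$ conjugates of $F$ and $F^{-1}$. The number cannot be reduced below $n$.

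We deduce that these groups are Hopfian, which answers questions of Cerveau and D\'eserti, and that factorizations into conjugates of a given germ pass from formal to convergent series.
\end{abstract}

\maketitle

\section{Introduction}

A subgroup of a group of germs is called a \emph{congruence subgroup} if it contains all elements of the group that agree with the identity up to some fixed order. Whether a germ belongs to such a subgroup can be read off from finitely many Taylor coefficients.

The normal subgroups of the classical linear groups have long been known \cite{D}, and the identity component of the smooth diffeomorphism group of a closed connected manifold is simple \cite{T}. For analytic germs the corresponding question has arisen in two ways. Kasner \cite{K}, O'Farrell \cite{O}, and O'Farrell and Zaitsev \cite{OZ1,OZ2} studied products of involutions or of reversible maps, that is, maps conjugate to their inverses. The problem there is to find the normal subgroup generated by certain conjugacy classes, and the number of factors needed. Their answers concern formal series, and both \cite{OZ1} and \cite{OZ2} leave the convergent case open. Cerveau and D\'eserti \cite{CD}, motivated by the holonomy of foliations, studied the group of holomorphic germs as an abstract group. They asked whether it can be isomorphic to a proper quotient of itself.

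\medskip
Let $\K$ be $\R$ or $\C$. Throughout, $G$ is one of the following groups of germs of $\K$-analytic diffeomorphisms of $(\K^n,0)$:
\begin{itemize}
\item all such germs, $n\ge1$ (the \emph{general case});
\item those preserving $\omega=dz_1\wedge\dots\wedge dz_n$, $n\ge2$ (the \emph{volume-preserving case});
\item those preserving $\omega=dz_1\wedge dz_2+\dots+dz_{n-1}\wedge dz_n$, $n$ even (the \emph{symplectic case}).
\end{itemize}
We put $G_0=G$ and
$$G_k=\{F\in G: F(z)=z+O(|z|^{k+1})\},\qquad k\ge1,$$
and say that $F$ has \emph{order} $k$ if $F\in G_k\setminus G_{k+1}$. (The word never refers to torsion, except in the phrase ``finite order''.) The corresponding groups of formal maps are $\hG$ and $\hG_k$. We write $L(F)$ for the linear part of $F$, and $\Lambda=L(G)$.

The closest earlier results are the following.

\begin{Thm}[{\cite[\S\S2, 5]{CD}}]
Consider the general case, with $\K=\C$.
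\begin{enumerate}
\item A normal subgroup of $G$ contains $G_1$ if it contains a germ whose linear part is a non-resonant contraction.
\item If $n=1$, every nontrivial normal subgroup of $\hG$ contains some $\hG_l$.
\end{enumerate}
\end{Thm}

Both parts are proved by showing that $HF$ is conjugate to $F$, for a suitable $F$ in the subgroup and all $H$ sufficiently tangent to the identity. For convergent germs this fails in general, because of small divisors and the \'Ecalle--Voronin moduli \cite{IY}. One might expect such analytic invariants to produce further normal subgroups. Our main result shows that they do not.

\begin{Thm}\label{main}
Let $F\in G$ have order $k\ge0$, and let $l=n(2k+3)$. Then every element of $G_l$ is a product of at most $20n$ conjugates of $F$ and $F^{-1}$. In particular, every nontrivial normal subgroup of $G$ is a congruence subgroup.
\end{Thm}

The number of factors has the right order of growth.

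\begin{Exa}
Let $n\ge2$ and $F(z)=(z_1,z_2+z_1^2,z_3,\dots,z_n)$. Each conjugate of $F^{\pm1}$ fixes a germ of complex hypersurface pointwise. So a product of fewer than $n$ of them fixes a complex analytic set of positive dimension. But every $G_l$ contains germs for which $0$ is an isolated fixed point in $\C^n$. An example is the time-one map of $\sum_i z_i^{l+1}\p_{i'}$, with $i'$ as in \S\ref{models}. Hence $20n$ cannot be replaced by any number less than $n$.
\end{Exa}

Theorem~\ref{main} leads to a complete list. Let $E=\sum z_j\p_j$, and call a vector field \emph{radial} if it is a function times $E$. For $n=1$ put
$$\cK=\{F\in G: F(z)=\lambda z+az^2+\lambda a^2z^3+O(z^4),\ \lambda=\pm1,\ a\in\K\}.$$
This is the condition that describes the formal products of involutions over $\C$ \cite{O}.

\begin{Thm}\label{list}
The nontrivial normal subgroups of $G$ are exactly the following:
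\begin{enumerate}
\item the groups $L^{-1}(\Gamma)$, where $\Gamma$ is a normal subgroup of $\Lambda$;
\item the groups $G_k$, $k\ge2$;
\item in the general case with $n\ge2$, two further groups for each $k\ge1$, consisting of the $F\in G_k$ whose term of degree $k+1$ is respectively divergence-free or radial;
\item for $n=1$, the two groups $\cK$ and $\cK\cap G_1$.
\end{enumerate}
The same list is valid for $\hG$.
\end{Thm}

Thus every homomorphism defined on $G$, continuous or not, is injective or factors through a group of finite jets. A group is \emph{Hopfian} if each of its surjective endomorphisms is injective. The next statement answers both questions on this property in \cite[\S5]{CD}, where it was proved for formal maps of one complex variable.

\begin{Cor}\label{hopf}
The groups $G$ and $\hG$ are Hopfian.
\end{Cor}

We also obtain a factorization theorem for arbitrary conjugacy classes.

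\begin{Thm}\label{factor}
Let $F\in G$.
\begin{enumerate}
\item If $H\in G$ is a product of $r$ conjugates of $F^{\pm1}$ in $\hG$, then it is a product of at most $r+20n$ conjugates of $F^{\pm1}$ in $G$.
\item If $\det L(F)$ is a root of unity, there is a number $r(F)$ such that every element of the normal subgroup generated by $F$ is a product of at most $r(F)$ conjugates of $F^{\pm1}$.
\end{enumerate}
\end{Thm}

The question of \cite{OZ1,OZ2} concerns particular choices of $F$. We return to it, and to time-reversal symmetries of symplectic germs, in Corollary~\ref{rev}.

\medskip
To prove Theorem~\ref{main} we solve the factorization problem approximately, at the cost of slightly shrinking the ball on which the maps are defined. We then win the radius back. A map is split into $2n+1$ factors, each extending across part of the sphere. Each factor that does not extend across the whole sphere is conjugated by an element of the normal subgroup that moves its singularities away. This does not change the class of the map modulo the normal subgroup, and a contraction argument completes the proof.

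The plan of fragmenting a map and then applying a fixed point theorem is modelled on Mather's work on commutators of diffeomorphisms \cite{M}. Our splitting lemma is a variant of one due to Forstneri\v c \cite[Theorem 4.1]{F}, and is proved by the same rapid iteration.

Theorem~\ref{main} is proved in \S\ref{proofmain}, Theorem~\ref{list} and Corollary~\ref{hopf} in \S\ref{normal}, and Theorem~\ref{factor} in \S\ref{factorization}.

\section{Notation and Preliminaries}

\subsection{Conventions}
We always work in $\C^n$, where $B_r$ is the open Euclidean ball of radius $r$ about $0$. When $\K=\R$, a holomorphic map, vector field or form is \emph{real} if its Taylor coefficients at $0$ are real. When $\K=\C$, all such objects count as real.

In the general case we put $\omega=0$. A holomorphic map $x$ is \emph{admissible} if $x^*\omega=\omega$, and a holomorphic vector field $X$ is admissible if $\cL_X\omega=0$. So $G$ consists of the real admissible invertible germs fixing $0$. We write composition as juxtaposition, and identify vector fields with maps into $\C^n$.

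The group $\Lambda\subset G$ is ${\sf GL}(n,\K)$, ${\sf SL}(n,\K)$ or ${\sf Sp}(n,\K)$. Its commutator subgroup $\Lambda'$ is ${\sf SL}(n,\K)$ or ${\sf Sp}(n,\K)$. Every normal subgroup of $\Lambda$ consists of scalars or contains $\Lambda'$ \cite{D}.

For $t>0$ put $F_t(z)=F(tz)/t$. The map $F\mapsto F_t$ is an automorphism of $G$ preserving each $G_k$. It is not inner in the volume-preserving and symplectic cases, unless $t=1$.

\subsection{Commutators}
We write
$$(F,H)=F^{-1}HFH^{-1}.$$
Let $\cC(F)$ consist of $\id$ and the conjugates of $F^{\pm1}$, and let $\cC(F)^r$ be the set of products of $r$ of its elements. This set is closed under inversion and conjugation. For all $H\in G$,
\begin{equation}\label{count}
\varphi\in\cC(F)^r\quad\Longrightarrow\quad(\varphi,H)\in\cC(F)^{2r}\quad\text{and}\quad\varphi^{-1}H\varphi\in\cC(F)^{2r}H.
\end{equation}

\subsection{Leading terms}\label{leading}
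For $k\ge1$, let $\g^k$ be the space of real admissible vector fields that are homogeneous of degree $k+1$. Taking the term of degree $k+1$ identifies $G_k/G_{k+1}$ with $\g^k$. If $F$ has order $k$, this term is its \emph{leading term}.

Suppose $H\in G_j$, $j\ge1$, has term $Z\in\g^j$. If $F\in G_k$, $k\ge1$, has term $X\in\g^k$, then $(F,H)\in G_{k+j}$ has term $[X,Z]$. For arbitrary $F\in G$, the commutator $(F,H)\in G_j$ has term $L(F)^*Z-Z$.

The $\Lambda$-modules $\g^k$ are classical (see \cite{FH}). In the general case with $n\ge2$, the module $\g^k$ is the sum of two non-isomorphic irreducible modules, the divergence-free fields and the radial fields. In all other cases it is irreducible. The Lie algebra of $\Lambda$ acts nontrivially on every irreducible summand, and for $n\ge2$ so does $\Lambda'$.

\begin{Lem}\label{faithful}
Each $A\in\Lambda\setminus\{\id\}$ acts nontrivially on each irreducible summand of $\g^1$.
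\end{Lem}

\begin{proof}
The kernel of the action is a normal subgroup, so it consists of scalars. A scalar $\zeta$ acts on $\g^1$ as multiplication by $\zeta$.
\end{proof}

\subsection{The operators $V$, $P$, $\Pi$ and $Q$}\label{potentials}
In the volume-preserving and symplectic cases $\omega$ has degree $p\ge2$, and $X\mapsto\iota_X\omega$ is a bijection from vector fields onto $(p-1)$-forms. Let $h$ be the radial homotopy operator of the Poincar\'e lemma, on domains star-shaped about $0$. It is bounded in the supremum norm on bounded domains, and raises the degree of homogeneous coefficients by one. It satisfies $dh+hd=\id$ on forms of positive degree.

A \emph{potential} is a holomorphic $(p-2)$-form $\alpha$. We define a vector field $V(\alpha)$, and the potential $P(u)$ of a vector field $u$, by
$$\iota_{V(\alpha)}\omega=d\alpha,\qquad P(u)=h(\iota_u\omega).$$
In the general case a potential is just a vector field, and $V$ and $P$ are the identity.

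In all cases $V(\alpha)$ is admissible, and $V(\cL_X\alpha)=[X,V(\alpha)]$ for admissible $X$. The operator $\Pi=VP$ is a projection onto the admissible fields. It preserves reality and the degree of homogeneous fields.

We also need a nonlinear version of $\Pi$. For a holomorphic map $x=\id+u$ put
$$Q(x)=x-w,\qquad\text{where }\ \iota_w\omega=h(x^*\omega-\omega),$$
and put $Q(x)=x$ in the general case. Then $Q(x)=x$ for admissible $x$, and $Q$ preserves reality and does not lower the order of contact with $\id$. The form $x^*\omega-\omega$ is $d\iota_u\omega$ plus a polynomial in $Du$ without constant or linear terms. So the derivative of $Q$ at $\id$ is $\Pi$.

\subsection{Spaces of maps}\label{spaces}
Let $U\ni0$ be a bounded domain and $m\ge1$. We denote by $\cE_m(U)$ the complex Banach space of bounded holomorphic maps $u\colon U\to\C^n$ with $u(z)=O(|z|^{m+1})$, with the supremum norm. We put $\cM_m(U)=\id+\cE_m(U)$. A real admissible element of $\cM_m(U)$ defines an element of $G_m$.

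The following standard consequences of Cauchy's estimates will be used freely. Let $U'\ni0$ be a subdomain at distance at least $d$ from $\p U$. Composition, inversion and the time-one flow $X\mapsto\exp X$ are holomorphic maps into $\cM_m(U')$ on the balls of radius $cd$ about $\id$ (about $0$ for the flow), where $c=c(n)>0$. The distance of their values from $\id$ is bounded by a constant times the distances of the arguments from the centre. Their derivatives at the centre are $(u,v)\mapsto u+v$, $u\mapsto-u$ and $X\mapsto X$. More generally, $(x,y)\mapsto xy$ is holomorphic near any pair for which the image of $y$ is relatively compact in the domain of $x$.

\section{Model Vector Fields}\label{models}

Until the end of Proposition~\ref{core} we fix $k\ge1$ and put
$$l=n(2k+1).$$
For $n\ge2$ choose a permutation $i\mapsto i'$ of $\{1,\dots,n\}$ without fixed points. In the symplectic case take the one that exchanges $2j-1$ and $2j$ for each $j$. For $n=1$ put $1'=1$. The fields
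$$X_i=z_i^{k+1}\p_{i'},\qquad i=1,\dots,n,$$
belong to $\g^k$.

\subsection{Brackets}

\begin{Lem}\label{bracket}
Let $\alpha$ be a potential on $B_r$ that is divisible by $z_i^{2k+2}$. Then $V(\alpha)=[X_i,Z]$ for an admissible field $Z$ on $B_r$ with $Z(0)=0$. The operator $\alpha\mapsto Z$ can be chosen linear, continuous for locally uniform convergence, and reality-preserving. If $\alpha$ is homogeneous, then $Z$ is homogeneous, of degree $k$ less than that of $V(\alpha)$.
\end{Lem}

\begin{proof}
For $n=1$ we have $[X_1,Z]=z^{2k+2}(Z/z^{k+1})'$, so we take
$$Z(z)=z^{k+1}\int_0^z\alpha(t)\,t^{-2k-2}\,dt.$$
For $n\ge2$ and any potential $\beta$,
$$\cL_{X_i}\beta=z_i^{k+1}\p_{i'}\beta+z_i^k\,\Theta\beta.$$
Here $\p_{i'}$ acts on coefficients. The constant operator $\Theta$ is $\beta\mapsto(k+1)\,dz_i\wedge\iota_{\p_{i'}}\beta$ on forms, and $\beta\mapsto-(k+1)\beta_i\,\p_{i'}$ on vector fields. In both cases $\Theta^2=0$. Let $J$ denote integration of the coefficients from $0$ in the variable $z_{i'}$. Then
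$$\beta=z_i^{-k-1}J\alpha-z_i^{-k-2}J^2\Theta\alpha$$
is holomorphic on $B_r$, vanishes to order at least $k+2$ at $0$, and satisfies $\cL_{X_i}\beta=\alpha$. Take $Z=V(\beta)$.
\end{proof}

\begin{Cor}\label{rightinverse}
For $0<r'<r$ there are bounded, reality-preserving linear operators $R_i\colon\cE_l(B_r)\to\cE_{l-k}(B_{r'})$, with admissible values, such that
$$\sum_{i=1}^n[X_i,R_iu]=\Pi u.$$
They lower the degree of homogeneous fields by $k$.
\end{Cor}

\begin{proof}
Each monomial of $P(u)$ has degree greater than $n(2k+1)$, so it is divisible by some $z_i^{2k+2}$. Let $\alpha_i$ be the sum of the terms for which $i$ is the least such index. It is obtained by successively removing and retaining Taylor polynomials in single variables, so it is holomorphic on $B_r$ and depends continuously on $u$. Apply Lemma~\ref{bracket} to $\alpha_i$ and restrict to $B_{r'}$.
\end{proof}

\subsection{Limits of conjugates}

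\begin{Def}
An element $F$ of order $k\ge1$ is \emph{good} if $n=1$ or its leading term is not radial. A map $\Psi\in\cM_k(B_3)$ is a \emph{limit of $F$} if, for all small $t>0$, there is a conjugate $\Psi^t\in\cM_k(B_3)$ of $F_t$ in $G$ such that $\Psi^t\to\Psi$ as $t\to0$.
\end{Def}

Limits of $F$ are real and admissible.

\begin{Lem}\label{limits}
Let $F$ be good, of order $k$, and let $1\le i\le n$. For a sequence of numbers $s\in\K\setminus\{0\}$ tending to $0$, there are limits of $F$ of the form
$$\Psi_{i,s}=\id+sX_i+o(s)\qquad\text{in }\cM_k(B_3).$$
\end{Lem}

\begin{proof}
If $n=1$, all the $F_t$ are conjugate. So $F_\tau=\id+c\tau^kX_1+O(\tau^{k+1})$, where $c\ne0$, is a limit of $F$ for each small $\tau>0$.

Let $n\ge2$ and let $X$ be the leading term. Choose $v\in\K^n$ such that $v$ and $X(v)$ are linearly independent. In the symplectic case we can arrange that $\omega(v,X(v))\ne0$, since this number is a nonzero multiple of the Hamiltonian of $X$ at $v$. Some $A\in\Lambda'$ takes the basis vector $e_i$ to $v$, and $e_{i'}$ to a multiple of $X(v)$. After conjugating by $A$, we may therefore assume that the coefficient $c$ of $z_i^{k+1}\p_{i'}$ in $X$ is nonzero.

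Fix $\mu>0$ and define $a=a(t)>0$ by $t^ka^{k+2}=\mu$. As $t\to0$ we have $a\to\infty$ and $ta\to0$. Let $D\in\Lambda'$ multiply $z_i$ by $a$ and $z_{i'}$ by $1/a$, and fix the other coordinates. In passing from $F$ to $D^{-1}F_tD$, the coefficient of $z^\alpha\p_j$ is multiplied by $t^{|\alpha|-1}a^m$ for an integer $m\le|\alpha|+1$. Equality holds only for the monomials $z_i^{|\alpha|}\p_{i'}$, and
$$t^{|\alpha|-1}a^{|\alpha|+1}=\mu\,(ta)^{|\alpha|-k-1}.$$
The coefficients of $F$ grow at most geometrically. Hence $D^{-1}F_tD\to\id+c\mu X_i$ uniformly on $B_3$, and we take $s=c\mu$.
\end{proof}

The derivative of $Z\mapsto(\Psi,\exp Z)$ at $Z=0$ is $Z\mapsto\Psi^*Z-Z$, where $\Psi^*Z=(D\Psi)^{-1}Z\circ\Psi$. For $0<r'<r<3$, Taylor's formula and Cauchy's estimates give
\begin{equation}\label{difference}
\bigl\|s^{-1}(\Psi_{i,s}^*Z-Z)-[X_i,Z]\bigr\|_{B_{r'}}\le o(1)\,\|Z\|_{B_r}\qquad(s\to0),
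\end{equation}
where $o(1)$ does not depend on $Z$.

\begin{Lem}\label{good}
If $F$ has order $j\ge0$, then $\cC(F)^2$ contains a good element of order at most $j+1$.
\end{Lem}

\begin{proof}
For $n\ge2$, a nonzero homogeneous divergence-free field is not radial. Suppose $j=0$. By Lemma~\ref{faithful} there is $Z\in\g^1$, divergence-free if $n\ge2$, with $L(F)^*Z\ne Z$. Then $(F,\exp Z)$ is good, of order $1$.

If $j\ge1$ and $F$ is not good, we are in the general case with $n\ge2$, and the leading term is $fE$ for some $f\ne0$. For $Z=z_1^2\p_2$, the commutator $(F,\exp Z)$ has leading term $fZ-Z(f)E$, which is not radial.
\end{proof}

\section{A Splitting Lemma}

\subsection{The domains}
A \emph{bump} is a smooth non-negative function on $\C^n$ that is invariant under complex conjugation. Its \emph{size} is the largest of the supremum norms on $B_2$ of the function, its gradient and its Hessian. For a bump $a$ of size at most $1$, and $1\le r\le2$, put
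$$U(a,r)=\{z\in B_2:|z|^2<r+a(z)\}.$$
This set is convex and lies between $B_1$ and $B_{\sqrt3}$. Since the gradient of $|z|^2-a$ is at most $5$,
\begin{equation}\label{nbhd}
\text{the $d/5$-neighbourhood of $U(a,r-d)$ lies in $U(a,r)$.}
\end{equation}

Fix bumps $a,b_+,b_-$ whose sizes add up to at most $1$, with $b_+b_-=0$. Write $U(r)=U(a,r)$ and $U_\pm(r)=U(a+b_\pm,r)$. Then
$$U_+(r)\cap U_-(r)=U(r),\qquad U_+(r)\cup U_-(r)=U(a+b_++b_-,r).$$
In this section $C$ denotes constants depending only on $n$ and $l$.

\subsection{Splitting of vector fields}
We use H\"ormander's theorem \cite[Theorem 2.2.3]{H}. On a bounded pseudoconvex domain, every $\bar\p$-closed $(0,1)$-form $\eta$ with $L^2$ coefficients equals $\bar\p w$ for some $w$ with $\|w\|_{L^2}\le c\|\eta\|_{L^2}$, where $c$ depends only on the dimension and the diameter. The solution of least norm depends linearly on $\eta$.

\begin{Lem}\label{linear}
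Let $1\le r-2d<r\le2$. There are reality-preserving linear operators
$$\cE_l(U(r))\to\cE_l(U_\pm(r-2d)),\qquad u\mapsto u_\pm,$$
of norm at most $Cd^{-n-2}$ and with admissible values, such that $u_++u_-=\Pi u$ near $0$.
\end{Lem}

\begin{proof}
Put $\Omega_\pm=U_\pm(r-d)$ and $\Omega=\Omega_+\cup\Omega_-$, a convex domain. By \eqref{nbhd}, a point of $\Omega_+$ at distance less than $d/5$ from $\Omega_-$ lies in $U(r)$. So there is a smooth $\chi\colon\C^n\to[0,1]$ with $|\nabla\chi|\le C/d$, equal to $0$ near $\Omega_+\setminus U(r)$ and to $1$ near $\Omega_-\setminus U(r)$.

After extension by zero, $\chi u$ is smooth on $\Omega_+$, $(1-\chi)u$ is smooth on $\Omega_-$, and $u\,\bar\p\chi$ is a smooth $\bar\p$-closed form on $\Omega$. Let $w$ be the solution of least norm of $\bar\p w=u\,\bar\p\chi$ on $\Omega$. The maps
$$v_+=\chi u-w,\qquad v_-=(1-\chi)u+w$$
are holomorphic on $\Omega_\pm$, have $L^2$ norm at most $C\|u\|/d$, and add up to $u$ near $0$. By \eqref{nbhd} and Cauchy's estimates, $\Pi v_\pm$ is bounded by $Cd^{-n-2}\|u\|$ on $U_\pm(r-2d)$.

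Let $u_\pm$ be $\Pi v_\pm$ minus its Taylor polynomial of degree $l$. The two polynomials are admissible, and their sum is zero because $\Pi u=O(|z|^{l+1})$. So $u_\pm$ have the required properties, except possibly reality. If $\K=\R$, average each operator with its conjugate under $u(z)\mapsto\overline{u(\bar z)}$.
\end{proof}

\subsection{Splitting of maps}

\begin{Lem}\label{split}
Let $1\le r'<r\le2$. There are holomorphic maps $x\mapsto x_\pm$ from a neighbourhood of $\id$ in $\cM_l(U(r))$ to $\cM_l(U_\pm(r'))$ that fix $\id$, preserve reality and have admissible values, such that
$$x=x_+x_-\quad\text{as germs at $0$, whenever $x$ is admissible.}$$
\end{Lem}

\begin{proof}
Put $d_\nu=2^{-\nu-4}(r-r')$, $r_0=r$ and $r_{\nu+1}=r_\nu-4d_\nu$. Then $r_\nu$ decreases to $r_\infty=(r+r')/2$. For $x=\id+u\in\cM_l(U(r_\nu))$, take $u_\pm$ from Lemma~\ref{linear} with $d=d_\nu$, and set
$$\Xi_\nu(x)=Q\bigl(\exp(-u_+)\,x\,\exp(-u_-)\bigr)\in\cM_l(U(r_{\nu+1})).$$
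Let $\rho_\nu=cd_\nu^{\,n+3}$, where $c>0$ is small and independent of $\nu$. By \eqref{nbhd} and \S\ref{spaces}, for $\|u\|<\rho_\nu$ the triple product is defined on $U(r_\nu-3d_\nu)$ and is within $Ccd_\nu$ of $\id$. Hence $\Xi_\nu$ is holomorphic for $\|u\|<\rho_\nu$, and $\|\Xi_\nu(x)-\id\|\le1$ there. It fixes $\id$, and its derivative at $\id$ is $u\mapsto\Pi(u-\Pi u)=0$. By Schwarz's lemma,
$$\|\Xi_\nu(x)-\id\|\le(\|u\|/\rho_\nu)^2.$$

Define $x^0=x$ and $x^{\nu+1}=\Xi_\nu(x^\nu)$, and write $x^\nu=\id+u^\nu$. Put $\kappa=2^{-n-3}$, so that $\rho_{\nu+1}=\kappa\rho_\nu$, and let $\epsilon_\nu=\|u^\nu\|/(\kappa\rho_\nu)^2$. The last inequality says that $\epsilon_{\nu+1}\le\epsilon_\nu^2$. So if $\epsilon_0<1$ the iteration continues indefinitely, with $\|u^\nu\|\le\epsilon_0\rho_\nu^2$. It follows that $\|u^\nu_\pm\|\le C\epsilon_0d_\nu$ on $U_\pm(r_\infty)$.

On a domain between $U_\pm(r')$ and $U_\pm(r_\infty)$, the $C^1$ norms of the $u_\pm^\nu$ therefore have sum $O(\epsilon_0)$. For small $\epsilon_0$ the limits
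$$x_+=\lim_{\nu\to\infty}\exp(u_+^0)\cdots\exp(u_+^\nu),\qquad x_-=\lim_{\nu\to\infty}\exp(u_-^\nu)\cdots\exp(u_-^0)$$
exist uniformly on $U_\pm(r')$, and uniformly in $x$. They are admissible and holomorphic in $x$, and are real if $x$ is real.

If $x$ is admissible, then $Q$ changes nothing at any step, so near $0$
$$x=\exp(u_+^0)\cdots\exp(u_+^\nu)\,x^{\nu+1}\exp(u_-^\nu)\cdots\exp(u_-^0).$$
Now let $\nu\to\infty$.
\end{proof}

\section{Extension Across the Sphere}

\subsection{Fragmentation}
Let $\xi_1,\dots,\xi_{2n}$ be the real and imaginary parts of $z_1,\dots,z_n$, and put $\gamma=1/(2n)$. At each point of the unit sphere, some $|\xi_j|$ exceeds $\gamma$. Take a smooth function $\theta$ on $\R$ that vanishes on $(-\infty,0]$ and is positive elsewhere. Define bumps
$$b_j^+=\tau\,\theta(\gamma^2-\xi_j^2),\qquad b_j^-=\tau\,\theta(\xi_j^2-\gamma^2),$$
with $\tau>0$ so small that all their sizes add up to at most $1$. Put
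$$U_0=U(b_1^-+\dots+b_{2n}^-,1),\qquad U_j=U(b_j^+,1)\quad(1\le j\le2n).$$
Then $U_0\supset\overline{B_1}$. For $j\ge1$, the domain $U_j$ contains all of $\overline{B_1}$ except the compact set
$$\Sigma_j=\{z:|z|=1,\ |\xi_j|\ge\gamma\}.$$

\begin{Pro}\label{fragment}
For every $\rho>1$ there are holomorphic maps $x\mapsto x_j$, $0\le j\le2n$, from a neighbourhood of $\id$ in $\cM_l(B_\rho)$ to $\cM_l(U_j)$, that fix $\id$, preserve reality and have admissible values, such that
$$x=x_1x_2\cdots x_{2n}\,x_0\quad\text{as germs, whenever $x$ is admissible.}$$
\end{Pro}

\begin{proof}
We may assume $\rho^2\le2$. Choose $\rho^2=r_0>r_1>\dots>r_{2n}=1$, and put $y_0=x$, a map on $U(0,r_0)$. For $j=1,\dots,2n$, apply Lemma~\ref{split} to $y_{j-1}$, with
$$a=b_1^-+\dots+b_{j-1}^-,\qquad b_\pm=b_j^\pm,\qquad r=r_{j-1},\qquad r'=r_j.$$
Let $x_j$ be the restriction of $(y_{j-1})_+$ to $U_j$, and let $y_j=(y_{j-1})_-$. Finally put $x_0=y_{2n}$.
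\end{proof}

\subsection{Moving the singularities}

\begin{Lem}\label{push}
Let $F$ be good, of order $k$, and let $1\le j\le2n$. There are a limit $\Psi_j$ of $F$ and an element $H_j\in G$, both holomorphic on $B_3$ and as close to $\id$ there as we wish, such that $\varphi_j=(\Psi_j,H_j)$ maps $\overline{B_1}$ into $U_j$.
\end{Lem}

\begin{proof}
We have $\xi_j=\xi(z_i)$ for some $i$, where $\xi$ is the real or the imaginary part. Put $\zeta=1$ or $\zeta=\sqrt{-1}$ accordingly. The set
$$\Delta=\{t\in\C:|t|\le1,\ |\xi(t)|\ge\gamma\}$$
consists of two disjoint segments of the disc, and does not contain $0$. The function $\sigma(t)=-\zeta\operatorname{sign}\xi(t)$ is locally constant near $\Delta$ and satisfies $\sigma(\bar t)=\overline{\sigma(t)}$. Apply Runge's theorem to $\sigma(t)/t^{2k+2}$ and symmetrize. This gives a polynomial $q$ with real coefficients, divisible by $t^{2k+2}$, such that $q-\sigma$ and $q'$ are as small as we wish on $\Delta$.

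Let $Y=V\bigl(q(z_i)P(\p_i)\bigr)$. This field is $q(z_i)\p_i$ plus $q'(z_i)$ times a fixed linear field. On $\Sigma_j$ it is thus close to $\sigma(z_i)\p_i$. For the Hermitian product we have
$$\operatorname{Re}\langle\sigma(z_i)e_i,z\rangle=-|\xi_j|\le-\gamma\quad\text{on }\Sigma_j,$$
so we may assume that $\operatorname{Re}\langle Y(z),z\rangle<0$ on $\Sigma_j$.

By Lemma~\ref{bracket}, $Y=[X_i,Z]$ for a real admissible polynomial field $Z$ with $Z(0)=0$. By \eqref{difference} we can choose $\Psi_j=\Psi_{i,s}$, with $s$ small, so that $W=s^{-1}(\Psi_j^*Z-Z)$ also satisfies $\operatorname{Re}\langle W(z),z\rangle<0$ on $\Sigma_j$. Put $H_j=\exp(\epsilon Z/s)$, with $\epsilon>0$. Then
$$\varphi_j=\id+\epsilon W+O(\epsilon^2)\quad\text{on }B_2.$$
On some open neighbourhood $O$ of $\Sigma_j$ we have $\operatorname{Re}\langle W(z),z\rangle\le-c<0$. So for small $\epsilon$, the map $\varphi_j$ sends $O\cap\overline{B_1}$ into $B_1$. The set $\overline{B_1}\setminus O$ is a compact subset of $U_j$, and is also sent into $U_j$ for small $\epsilon$.
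\end{proof}

\section{The Congruence Subgroup Property}\label{proofmain}

\begin{Pro}\label{core}
If $F$ is good, of order $k$, and $l=n(2k+1)$, then $G_l\subset\cC(F)^{10n}$.
\end{Pro}

\begin{proof}
$1^\circ$: \emph{An operator that enlarges the ball.}
Take $\Psi_j$, $H_j$ and $\varphi_j$ from Lemma~\ref{push}, so close to $\id$ that $\varphi_j^{\pm1}$ are defined on $B_2$. By compactness there is $\rho_3\in(1,2)$ such that
$$\overline{B_{\rho_3}}\subset U_0,\qquad\varphi_j(\overline{B_{\rho_3}})\subset U_j\quad(1\le j\le2n).$$
Fix $1<\rho_1<\rho_2<\rho_3$. Use Proposition~\ref{fragment} with $\rho=\rho_1$ to define
$$S(x)=(\varphi_1^{-1}x_1\varphi_1)\cdots(\varphi_{2n}^{-1}x_{2n}\varphi_{2n})\,x_0.$$
This is a holomorphic map from a neighbourhood of $\id$ in $\cM_l(B_{\rho_1})$ to $\cM_l(B_{\rho_3})$, and it fixes $\id$. Its values are admissible. Hence its derivative $S'$ at $\id$ is a bounded operator whose values are admissible vector fields.

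\medskip
$2^\circ$: \emph{An operator that reduces the norm.}
Take $R_i\colon\cE_l(B_{\rho_3})\to\cE_{l-k}(B_{\rho_2})$ from Corollary~\ref{rightinverse}. Take limits $\Psi_{2n+i}=\Psi_{i,s_i}$ from Lemma~\ref{limits}, for $1\le i\le n$, with the $s_i$ small. For $y=\id+u$ put
$$T(y)=\Bigl(\prod_{i=1}^n\bigl(\Psi_{2n+i},\exp(R_iu/s_i)\bigr)\Bigr)^{-1}y.$$
Each commutator agrees with $\id$ up to degree $k+(l-k)=l$. So $T$ is a holomorphic map from a neighbourhood of $\id$ in $\cM_l(B_{\rho_3})$ to $\cM_l(B_{\rho_1})$, and it fixes $\id$. Let $T'$ be its derivative at $\id$. For admissible $u$ we have $u=\Pi u=\sum[X_i,R_iu]$, so
$$T'u=\sum_{i=1}^n\Bigl([X_i,R_iu]-s_i^{-1}\bigl(\Psi_{2n+i}^*R_iu-R_iu\bigr)\Bigr).$$
Neither $S'$ nor the $R_i$ depend on the $s_i$. By \eqref{difference} we can therefore fix the $s_i$ so small that
\begin{equation}\label{quarter}
\|T'S'\|\le\tfrac14.
\end{equation}

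\medskip
$3^\circ$: \emph{A fixed point.}
Keep the $H_j$, $R_i$, $s_i$ and the maps $x\mapsto x_j$ fixed. Let $\Psi_1,\dots,\Psi_{3n}$ vary in $\cM_k(B_3)$ near the values just chosen, with $\varphi_j=(\Psi_j,H_j)$ varying accordingly. The formulas for $S$ and $T$ still make sense, and are holomorphic in these parameters. Take one more parameter $f\in\cM_l(B_3)$ near $\id$, and consider
$$\Phi(g)=T(S(fg)),\qquad g\in\cM_l(B_{\rho_1})\text{ near }\id.$$
This is jointly holomorphic in $g$ and the parameters. At the original values of the $\Psi_j$ and $f=\id$, it fixes $\id$ and has derivative $T'S'$ there. By \eqref{quarter} and continuity, there are $\delta>0$ and a neighbourhood $\mathcal N$ of the original parameter values such that, for parameters in $\mathcal N$,
$$\|\Phi(\id)-\id\|\le\delta/2,\qquad\|D\Phi(g)\|\le1/2\quad\text{for }\|g-\id\|\le\delta.$$
So $\Phi$ is a contraction of this closed ball into itself. If the parameters are real and admissible, then $\Phi$ preserves the closed subset of real admissible maps. Its fixed point is then real and admissible.

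\medskip
$4^\circ$: \emph{Counting the factors.}
Let $H\in G_l$. As $t\to0$, we have $H_t\to\id$ in $\cM_l(B_3)$, and suitable conjugates $\Psi_j^t$ of $F_t$ tend to the $\Psi_j$. (Here $H_t$ is the dilate of $H$.) Choose $t$ so small that the $\Psi_j^t$ and $f=H_t$ form a point of $\mathcal N$. Let $g$ be the corresponding fixed point, and write $\cC=\cC(F_t)$.

We now compute with germs, in $G$. By \eqref{count}, each $\varphi_j$ lies in $\cC^2$, so $\varphi_j^{-1}x_j\varphi_j\in\cC^4x_j$. Since $\cC^4$ is invariant under conjugation, $S(x)\in\cC^{8n}x$ for real admissible $x$. Similarly $T(y)\in\cC^{2n}y$ for real admissible $y$. Therefore
$$g=T(S(fg))\in\cC^{10n}fg.$$
Cancelling $g$ and inverting, we get $H_t=f\in\cC(F_t)^{10n}$. Dilation is an automorphism of $G$, so $H\in\cC(F)^{10n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{good} there is a good $F'\in\cC(F)^2$ of order $k'\le k+1$. Then
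$$G_{n(2k+3)}\subset G_{n(2k'+1)}\subset\cC(F')^{10n}\subset\cC(F)^{20n}.\qedhere$$
\end{proof}

The formal counterpart is much easier.

\begin{Pro}\label{formal}
Theorem~\ref{main} holds in $\hG$, with $4n$ in place of $20n$.
\end{Pro}

\begin{proof}
Lemma~\ref{good} holds in $\hG$. So it suffices to show that $\hG_l\subset\cC(F)^{2n}$ when $F$ is good, of order $k$, and $l=n(2k+1)$.

Let $X$ be the leading term. By the proof of Lemma~\ref{limits}, each $X_i$ is a limit of scalar multiples of fields $A^*X$ with $A\in\Lambda'$. By Corollary~\ref{rightinverse}, for each $j\ge l$ the linear map
$$(\g^{j-k})^n\to\g^j,\qquad(Z_i)\mapsto\sum_i[A_i^*X,Z_i],$$
is therefore onto for some $(A_i)\in(\Lambda')^n$. As $\Lambda'$ is a connected analytic manifold, it is onto for an open dense set of $(A_i)$. By Baire's theorem one choice works for all $j$. Put $F_i=A_i^{-1}FA_i$.

Let $H\in\hG_l$. Suppose $H_i\in\hG_1$ satisfy $\prod_i(F_i,H_i)\equiv H$ modulo $\hG_j$, as holds for $j=l$ with $H_i=\id$. Replace $H_i$ by $H_i\exp Z_i$, with $Z_i\in\g^{j-k}$. Since $\hG_1$ centralises $\hG_j/\hG_{j+1}$, this changes the product by $\sum[A_i^*X,Z_i]$ modulo $\hG_{j+1}$. So we can achieve the congruence modulo $\hG_{j+1}$. The process converges formally.
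\end{proof}

\section{Normal Subgroups of $G$}\label{normal}

\subsection{The modules $\n^j$}

\begin{Lem}\label{sums}
Let $X\in\g^j$ generate the $\Lambda$-submodule $M$. There is $r$ such that every element of $M$ is a sum of at most $r$ elements $\pm A^*X$, $A\in\Lambda$.
\end{Lem}

\begin{proof}
The tangent spaces to the orbit of $X$ span a submodule $M'\subset M$. The Lie algebra of $\Lambda$ acts trivially on $M/M'$, so $M'=M$ by \S\ref{leading}. Hence for some $m$ the map $(A_1,\dots,A_m)\mapsto\sum A_i^*X$ into $M$ is a submersion at some point. The differences of its values form a $\Lambda$-invariant neighbourhood $O$ of $0$ in $M$.

Each irreducible summand of $M$ is spanned by the $\Lambda$-translates of $z_1^{j+1}\p_{1'}$ or of $z_1^jE$. Diagonal matrices in $\Lambda$ multiply these two fields by arbitrarily small numbers. So the lines through their translates lie in $O$, and every element of $M$ is a sum of $\dim M$ elements of $O$.
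\end{proof}

Let $N$ be a nontrivial normal subgroup of $G$, and let $\n^j\subset\g^j$ be the image of $N\cap G_j$. It is a $\Lambda$-invariant additive subgroup, and hence a submodule by Lemma~\ref{sums}. By \S\ref{leading},
\begin{equation}\label{ideal}
[\n^j,\g^i]\subset\n^{i+j},\qquad(A^*-1)\g^j\subset\n^j\quad\text{for }A\in L(N).
\end{equation}
Since $N$ contains some $G_l$ by Theorem~\ref{main},
\begin{equation}\label{fill}
\n^j=\g^j\text{ for all }j\ge k\quad\Longrightarrow\quad N\supset G_k.
\end{equation}

\begin{Lem}\label{climb}
If $n\ge2$ and $\n^j\ne0$, then $\n^{j+1}=\g^{j+1}$.
\end{Lem}

\begin{proof}
In the volume-preserving and symplectic cases the modules are irreducible, and $[z_1^{j+1}\p_2,z_2^2\p_1]\ne0$. In the general case $\n^j$ contains $z_1^{j+1}\p_2$ or $z_1^jE$. We have
$$[z_1^{j+1}\p_2,\,z_2^2\p_2]=2z_1^{j+1}z_2\p_2,\qquad[z_1^jE,\,z_2^2\p_1]=z_1^jz_2^2\p_1-jz_1^{j-1}z_2^2E.$$
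Neither bracket is radial, and their divergences $2z_1^{j+1}$ and $-j(n+j)z_1^{j-1}z_2^2$ are nonzero. So $\n^{j+1}$ lies in neither of the two irreducible summands.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem~\ref{list}]
The groups in (1)--(3) are normal by \S\ref{leading}. The group $\cK$ consists of the germs with multiplier $\pm1$ whose Schwarzian derivative vanishes at $0$. It is a normal subgroup by the chain rule for the Schwarzian. Conversely, let $N$ be as above.

\medskip
$1^\circ$: $n\ge2$. If $L(N)\ne\{\id\}$, then $\n^1=\g^1$ by \eqref{ideal} and Lemma~\ref{faithful}. By Lemma~\ref{climb} and \eqref{fill}, $N\supset G_1$, so $N$ is as in (1).

If $N\subset G_1$, let $k$ be least with $\n^k\ne0$. Then $G_{k+1}\subset N\subset G_k$, so $N$ is determined by the submodule $\n^k$ and appears in the list.

\medskip
$2^\circ$: $n=1$. Each $\g^j$ is a line, on which a multiplier $\lambda$ acts by $\lambda^j$, and
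$$[z^{j+1}\p,z^{i+1}\p]=(i-j)z^{i+j+1}\p.$$
So $\n^j\ne0$ implies $\n^{j+1}\ne0$ for $j\ge2$, and $\n^1\ne0$ implies $\n^3\ne0$. If $\n^1=0$, then $N\subset G_1$ by \eqref{ideal}, and $N=G_k$ for some $k\ge2$. If $\n^1$ and $\n^2$ are both nonzero, then $N\supset G_1$.

There remains the case $\n^1\ne0$, $\n^2=0$, in which $N\supset G_3$. Let $F=\lambda z+az^2+bz^3+\cdots$ belong to $N$. By \eqref{ideal}, $\lambda=\pm1$. If $\lambda=1$, then $N$ contains
$$F(-F(-z))=z+2(b-a^2)z^3+\cdots.$$
If $\lambda=-1$, it contains
$$F(F(z))=z-2(b+a^2)z^3+\cdots.$$
As $\n^2=0$, in both cases $b=\lambda a^2$. Thus $N\subset\cK$. Since $\n^1=\g^1$ and $N\supset G_3$, the group $N$ contains $\cK\cap G_1$, which has index $2$ in $\cK$. So $N$ is as in (4).

\medskip
The same proof applies to $\hG$, using Proposition~\ref{formal}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{hopf}]
No $G_l$ is abelian, as the brackets of leading terms show. By Theorem~\ref{main}, $G$ therefore has no nontrivial abelian normal subgroup. Suppose $G/N\cong G$ with $N\ne\{\id\}$. The image of $G_1$ in $G/N$ is a nilpotent normal subgroup, since $N$ contains some $G_l$. Its centre is an abelian normal subgroup, so the image is trivial.

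Hence $G$ is isomorphic to a quotient of $\Lambda$, in which the scalars become trivial because they are central. Every nontrivial normal subgroup of such a quotient contains the image of $\Lambda'$. But the nontrivial normal subgroups $G_k$ have trivial intersection. So the image of $\Lambda'$ is trivial and $G$ is abelian, a contradiction. The argument for $\hG$ is the same.
\end{proof}

\section{Factorization in $G$}\label{factorization}

\begin{proof}[Proof of Theorem~\ref{factor}]
We may assume $F\ne\id$. Take $l$ from Theorem~\ref{main}.

(1) Every element of $\hG$ agrees up to degree $l$ with an element of $G$, namely a product of a linear map and flows of homogeneous fields. Replace the formal conjugating maps by such approximations. The new product differs from $H$ by an element of $G_l$, and Theorem~\ref{main} applies.

(2) Let $N$ be the normal subgroup generated by $F$. Call a set \emph{bounded} if it lies in some $\cC(F)^r$. The group $G_l$ is bounded. For $1\le j<l$, Lemma~\ref{sums} shows that $\n^j$ is the image of a bounded subset of $N\cap G_j$. So $N\cap G_1$ is bounded, and it remains to show that $L(N)$ is the image of a bounded set.

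Put $A=L(F)$. If $A$ is scalar, it has finite order and $L(N)$ is finite. Otherwise $L(N)$ contains $\Lambda'$ with finite index. The map $B\mapsto(A,B)$ on $\Lambda'$ has nonzero derivative at $\id$. The conjugates of the image of this derivative span the Lie algebra of $\Lambda'$, which is simple. So for some $r$, the set $L(\cC(F)^r)$ contains a neighbourhood of $\id$ in $\Lambda'$. Being invariant under conjugation, it contains every transvection in $\Lambda'$. Each element of $\Lambda'$ is a product of a bounded number of transvections \cite{D}, and the result follows.
\end{proof}

Particular conjugacy classes give the following statements. We make no attempt to optimise the number of factors.

\begin{Cor}\label{rev}
For each $n$ there is a number $r$ with these properties.
\begin{enumerate}
\item In the general case with $\K=\C$, every germ with $\det L(F)=\pm1$ is a product of at most $r$ reversible germs.
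\item Every real or complex analytic symplectic germ is a product of at most $r$ analytic involutions $R$ with $R^*\omega=-\omega$.
\end{enumerate}
\end{Cor}

\begin{proof}
We combine Theorem~\ref{list} with Theorem~\ref{factor}(2).

(1) For $n\ge2$, a linear reflection normally generates the group of germs with $\det L(F)=\pm1$. For $n=1$, the involution $-z$ normally generates $\cK$. The germ $z/(1+z^2)^{1/2}$ is reversed by $\sqrt{-1}\,z$ and normally generates $G_2$. Every germ with multiplier $\pm1$ lies in $\cK G_2$.

(2) Let $A={\sf diag}(2,\frac12,\dots,2,\frac12)$, and let $R$ exchange $z_{2j-1}$ and $z_{2j}$ for each $j$. Then $R$ and $RA$ are involutions taking $\omega$ to $-\omega$. So every conjugate of $A^{\pm1}$ is a product of two such involutions, and $A$ normally generates $G$.
\end{proof}

\begin{Rem}
The analogue of Theorem~\ref{main} for $C^\infty$ germs is false, since the germs that agree with $\id$ to infinite order form a nontrivial normal subgroup. We have not treated analytic contact germs. We also do not know the best constant in Theorem~\ref{main}, which lies between $n$ and $20n$.
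\end{Rem}

\end{document}
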